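# Values of forms in quasi-polynomially many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary nonsingular form of degree $d$, the circle method has so far required a number of variables exponential in $d$. We show that $d^{O(\log d)}$ variables suffice for the Hardy–Littlewood formula to hold in $\ell^1$ over the represented value, with a power saving. The result covers systems of polynomials. In the same range we deduce the Bateman–Horn conjecture, the Hasse principle for every smooth hypersurface $F(x)+G(z)=0$, and the Hasse principle for almost all members of any pencil with smooth base locus. Weyl differencing is replaced by an entropy argument that takes only $O(\log d)$ steps.

## 1. Introduction

Fix $d\ge3$ and $r\ge1$. Let $f=(f_1,\dots,f_r)$ be polynomials in $\mathbb Z[x_1,\dots,x_n]$ of degrees $2\le d_i\le d$, with leading forms $F=(F_1,\dots,F_r)$. Put $D=\sum d_i$ and
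$$V^*=\{x\in\mathbb C^n:\operatorname{rank}(\partial F_i/\partial x_j)<r\},\qquad B=B(f)=n-\dim V^*.$$
For one nonsingular form, $B=n$.

Fix a nonzero smooth weight $w\ge0$ of compact support. For large $P$ and $N\in\mathbb Z^r$, let
$$R(N)=\sum_{x\in\mathbb Z^n,\ f(x)=N}w(x/P).$$
Write $e(t)=e^{2\pi it}$ and
$$C(a/b)=b^{-n}\sum_{x\bmod b}e(a\cdot f(x)/b),\qquad I(\gamma)=\int w(x)e(\gamma\cdot F(x))\,dx,$$
$$\mathfrak S(N)=\sum_{b\ge1}\ \sum_{a\bmod b}^{*}C(a/b)e(-a\cdot N/b),\qquad \mathfrak J(v)=\int_{\mathbb R^r}I(\gamma)e(-\gamma\cdot v)\,d\gamma .$$
The star means $\gcd(a_1,\dots,a_r,b)=1$. The Hardy–Littlewood prediction for $R(N)$ is
$$M(N)=\mathfrak S(N)\,\mathfrak J(N_1P^{-d_1},\dots,N_rP^{-d_r})\,P^{n-D}.$$

### Previous results

For forms of equal degree $d$, Birch [B] proved this prediction when $B>r(r+1)(d-1)2^{d-1}$. Van Ittersum [vI] made it quantitative in the coefficients, and Browning and Heath-Brown [BH] treated differing degrees. Rydin Myerson [RM] obtained the condition $n>d2^dr+r$ for generic systems. For one form and large $d$, the best known condition for the Hasse principle is $B\ge2^{d+1}-3$. This is due to Diao and Wurzinger [DW], after work of Browning and Prendiville [BP].

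Averaging over $N$ has so far saved only a constant factor. Destagnol and Sofos [DS] proved the Bateman–Horn conjecture for one polynomial when $B>(d-1)2^{d-1}$. The large-values estimate [DW, Proposition 3.1] gives the mean-square bound needed for such problems when $B\ge2^d-1$.

Much smaller bounds are known for special shapes such as diagonal forms, and on average over very large families of forms [BLS, Y]. Over $\mathbb F_q(t)$, Hase-Liu [HL] obtained a quadratic bound using cohomological estimates. I know of no earlier subexponential bound over $\mathbb Q$ for any of the results below.

### New results

Put
$$s=\lceil\log_2(4r^2d^3)\rceil,\qquad n_0(d,r)=r\binom{d+s-1}{s}.$$
Then $n_0(d,1)\le d^{\,3\log_2d+3}$. For fixed $d$ we have $n_0(d,r)\ll_d r(\log 2r)^{d-1}$.

**Theorem 1.** *Suppose that $B(f)\ge n_0(d,r)$. Then $\mathfrak S$ and $\mathfrak J$ converge absolutely, and there is $\delta=\delta(d,r)>0$ such that*
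$$\sum_{N\in\mathbb Z^r}|R(N)-M(N)|\ll_{f,w}P^{n-\delta}.$$

The trivial bound is $P^n$. The first two corollaries concern individual systems, with no exceptional set.

**Corollary 2 (Bateman–Horn and Chowla).** *Suppose that $B(f)\ge n_0(d,r)$ and that every $F_i$ is positive on $\operatorname{supp}w$. For every $A>0$,*
$$\sum_x w(x/P)\prod_{i}\Lambda(f_i(x))=P^n\Big(\int w\Big)\prod_p\frac{\#\{x\in\mathbb F_p^n:f_1(x)\cdots f_r(x)\ne0\}}{p^n(1-1/p)^r}+O\Big(\frac{P^n}{\log^AP}\Big).$$
*With the Möbius function in place of $\Lambda$, the sum is $O(P^n\log^{-A}P)$.*

**Corollary 3 (split equations).** *Let $f(x)$ and $g(z)$ be systems in disjoint sets of variables, $n$ in total. Suppose that $\deg f_i=\deg g_i=d_i$ and $B(f),B(g)\ge n_0(d,r)$. For the system $f(x)+g(z)$ and a product weight $w_1(x)w_2(z)$,*
$$R(N)\ge M(N)-O(P^{n-D-\delta})\quad\text{uniformly in }N.$$
*In particular, let $F$ and $G$ be nonsingular forms of degree $d$, each in at least $n_0(d,1)$ variables. Then the projective hypersurface $F(x)+G(z)=0$ satisfies the Hasse principle and weak approximation.*

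**Corollary 4 (almost all fibres).** *Let $F_1,\dots,F_r$ be forms of degree $d$.*

*(a) Suppose that $B(F)\ge n_0(d,r)$. The set of $N\in\mathbb Z^r$ for which $F(x)=N$ is soluble over $\mathbb R$ and every $\mathbb Z_p$, but not over $\mathbb Z$, has density zero.*

*(b) Suppose that $r=2$, that $F_1=F_2=0$ is a smooth complete intersection, and that $n\ge n_0(d,2)+2$. The set of $N\in\mathbb Z^2$ for which the hypersurface $N_2F_1=N_1F_2$ violates the Hasse principle has density zero.*

We do not prove an asymptotic formula for a prescribed $N$, nor the Hasse principle for every non-split form. The bound improves on $2^d$ only for large $d$. For example, $n_0(1000,1)<10^{61}$, while $2^{1000}>10^{301}$.

### The method

Take a prime $q$ slightly smaller than $P$ and write the values of a polynomial in base $q$. The lowest digit is controlled by Bézout's theorem. If a higher digit is poorly distributed, then it is poorly distributed all along the progressions $x+qay$. The defect therefore passes to the Taylor coefficients in the direction $y$. We show that this step halves the average position of the digits involved. After $O(\log d)$ steps, almost all the weight lies on lowest digits (§§2–3). A second moment along one more line turns this near-maximal entropy into equidistribution (§5).

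The argument is in the spirit of the arithmetic approach to the Kakeya problem [KT] and of Bourgain's induction on dimension for $k$-plane Besicovitch sets [Bo]. The last step is a version of Vinogradov's shifting argument.

Implied constants may depend on the polynomials, the weights and all fixed parameters, but never on $P$. We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the distance to the nearest integer.

## 2. The flattening argument

Fix $0<\eta<1$. For each large $P$, choose a prime $q$ with $P^{1-\eta}\le q\le2P^{1-\eta}$. Let $X$ be a random point of $\mathbb Z^n$ with $\Pr(X=x)$ proportional to $w(x/P)$. Then
$$\Pr(X\equiv x\bmod q)\ll q^{-n},\qquad |\Pr(X+h=x)-\Pr(X=x)|\ll |h|P^{-n-1}.\tag{1}$$
In particular, the laws of $X$ and $X+h$ differ by $O(|h|/P)$ in total variation.

A *digit system* $\Phi$ is a fixed finite list of pairs $(g_i,k_i)$, where $g_i\in\mathbb Z[x_1,\dots,x_n]$ and $k_i\ge1$ is an integer. It defines a map
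$$\Phi(x)=(g_i(x)\bmod q^{k_i})_i\in G_\Phi:=\prod_i\mathbb Z/q^{k_i}\mathbb Z .$$
A *density* on a finite set is a nonnegative function with mean $1$.

**Definition.** The system $\Phi$ is *$\theta$-flat* if there is $\delta>0$ such that
$$\Pr\big(\kappa(\Phi(X))>q^\theta\big)\ll P^{-\delta}$$
uniformly over all densities $\kappa$ on $G_\Phi$.

**Lemma 5.** *If $g_1,\dots,g_m$ are algebraically independent, then $\Phi=(g_i,k_i)_{i\le m}$ is $\theta$-flat for every $\theta>\sum(k_i-1)$.*

*Proof.* Some $m\times m$ minor $J$ of the Jacobian matrix is a nonzero polynomial. It remains nonzero modulo large $q$, so $\Pr(q\mid J(X))\ll1/q$ by (1).

Given $v\in\mathbb F_q^m$, there are $O(q^{n-m})$ points $x\in\mathbb F_q^n$ with $g(x)=v$ and $J(x)\neq0$. Indeed, once the $n-m$ variables not indexing the minor are fixed, these solutions are isolated, and Bézout's theorem applies.

The set $\{\kappa>q^\theta\}$ has at most $q^{\sum k_i-\theta}$ elements. By (1), the required probability is $O(q^{-1}+q^{\sum k_i-\theta-m})$. ∎

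For $y\in\mathbb Z^n$, define integer polynomials $\partial_y^{[j]}g$ by
$$g(x+ty)=\sum_j\partial_y^{[j]}g(x)\,t^j.$$
Define the *truncation* and the *prolongation* of $\Phi$ by
$$\Phi_h=(g_i,\min(k_i,h))_i,\qquad \Phi^y=(\partial_y^{[j]}g_i,\ k_i-j)_{i,\ 0\le j<k_i}.$$
Let $k=\max k_i$. Put $\lambda_h=\frac1h-\frac1{h+1}$ for $1\le h<k$, and $\lambda_k=\frac1k$. Thus
$$\sum_{h=l}^k\lambda_h=\frac1l\qquad(1\le l\le k).\tag{2}$$

**Lemma 6.** *Fix $y\in\mathbb Z^n$. Suppose that $(\Phi_h)^y$ is $\theta_h$-flat for each $1\le h\le k$. Then $\Phi$ is $\theta$-flat with $\theta=\sum_h\lambda_h\theta_h$.*

*Proof.* Let $G_h$ and $H_h$ be the groups attached to $\Phi_h$ and $(\Phi_h)^y$, and let $G_0,H_0$ be trivial. Reduction gives surjections $G_h\to G_{h-1}$ and $H_h\to H_{h-1}$. We regard functions on a quotient as functions on the groups above it.

For $a\in\mathbb Z$, define a homomorphism
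$$\mathrm{ev}_a:H_h\to G_h,\qquad (c_{ij})\mapsto\Big(\sum_jc_{ij}(qa)^j\Big)_i .$$
It is well defined, commutes with reduction, and sends $(\Phi_h)^y(x)$ to $\Phi_h(x+qay)$.

*Step 1: interpolation.* The kernel of $H_l\to H_{l-1}$ consists of the vectors
$$c_{ij}=q^{l-1-j}b_{ij}\qquad(k_i\ge l,\ \ 0\le j<l,\ \ b_{ij}\in\mathbb F_q),$$
with all other coordinates zero. The map $\mathrm{ev}_a$ sends such a vector to $(q^{l-1}\sum_jb_{ij}a^j)_i$.

Let $A$ be a set of $l$ integers that are distinct modulo $q$. By the Vandermonde determinant, $(\mathrm{ev}_a)_{a\in A}$ maps this kernel isomorphically onto $\ker(G_l\to G_{l-1})^l$. Hence it maps each fibre of $H_l\to H_{l-1}$ bijectively onto a product of $l$ fibres of $G_l\to G_{l-1}$.

*Step 2: new densities.* Let $\kappa$ be a density on $G_k=G_\Phi$. Let $\bar\kappa_l$ be its average over the fibres of $G_k\to G_l$. Put $\kappa_l=\bar\kappa_l/\bar\kappa_{l-1}$, with $\kappa_l=1$ where the denominator vanishes. Then $\kappa=\prod_{l\le k}\kappa_l$, and $\kappa_l$ has mean $1$ on every fibre of $G_l\to G_{l-1}$.

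Let $T=\lfloor P^\tau\rfloor$, where $0<\tau<\min(\eta,1-\eta)$ will be chosen below. Take any sets $A_l\subset\{1,\dots,T\}$ with $|A_l|=l$. By Step 1, $\prod_{a\in A_l}\kappa_l\circ\mathrm{ev}_a$ has mean $1$ on every fibre of $H_l\to H_{l-1}$. The product of these functions over $l\le h$ is therefore a density on $H_h$.

Let $\delta$ be an exponent valid for all the flatness hypotheses. A union bound shows that, outside an event of probability $O(T^{k^2}P^{-\delta})$,
$$\prod_{l\le h}\ \prod_{a\in A_l}\kappa_l(\Phi_l(X+qay))\le q^{\theta_h}\tag{3}$$
holds simultaneously for all $h\le k$ and all choices of $A_1,\dots,A_h$.

*Step 3: order statistics.* Fix a value of $X$ outside this event. For each $l$, let $A_l$ index the $l$ largest of the numbers $\kappa_l(\Phi_l(X+qay))$, $1\le a\le T$. Let $\rho_l$ be the $l$-th largest. Then (3) gives $\prod_{l\le h}\rho_l^{\,l}\le q^{\theta_h}$. By (2),
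$$\prod_{l\le k}\rho_l=\prod_{h\le k}\Big(\prod_{l\le h}\rho_l^{\,l}\Big)^{\lambda_h}\le q^\theta .$$
So $\kappa(\Phi(X+qay))\le q^\theta$ for every $a\le T$ outside $\bigcup_lA_l$, a set of at most $k^2$ elements.

Averaging over $a\le T$ and using (1), we obtain
$$\Pr\big(\kappa(\Phi(X))>q^\theta\big)\ll T^{k^2}P^{-\delta}+\frac1T+\frac{qT}{P}.$$
Choose $\tau<\delta/k^2$. All three terms are then bounded by negative powers of $P$, uniformly in $\kappa$. ∎

Define $E(\Phi)=\sum_i\binom{k_i}{2}$. This is the sum of the positions of all the digits, the lowest digit having position $0$.

**Proposition 7.** *Let $m\ge0$ and $y_1,\dots,y_m\in\mathbb Z^n$. Suppose that the polynomials*
$$\partial_{y_1}^{[j_1]}\cdots\partial_{y_m}^{[j_m]}g_i\qquad(j_1+\dots+j_m<k_i)$$
*are algebraically independent. Then $\Phi$ is $\theta$-flat for every $\theta>2^{-m}E(\Phi)$.*

*Proof.* For $m=0$, use Lemma 5 and $k_i-1\le\binom{k_i}2$. For $m\ge1$, each $(\Phi_h)^{y_1}$ satisfies the hypothesis with the directions $y_2,\dots,y_m$. By (2),
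$$\sum_h\lambda_hE\big((\Phi_h)^{y_1}\big)=\sum_h\lambda_h\sum_i\sum_{l\le\min(k_i,h)}\binom l2=\sum_i\sum_{l\le k_i}\frac{l-1}{2}=\frac12E(\Phi).$$
Since $\sum\lambda_h=1$, the result follows from the inductive hypothesis and Lemma 6. ∎

The exponent $\delta$ produced by this argument depends only on the $k_i$, $m$, $\theta$ and $\eta$.

## 3. Independence of the derivatives

We use two standard facts about dimension over $\mathbb C$.

**(D1)** Give the variables positive integer weights. If each equation of a system is either deleted or replaced by its part of highest weight, the dimension of the solution set does not decrease.

**(D2)** A closed cone of codimension $c$ meets a linear subspace $W$ in a set of codimension at most $c$ in $W$.

The restriction to the diagonal in the next proof is Birch's device.

**Lemma 8.** *Suppose that $B(f)\ge n_0(d,r)$. There are $y_1,\dots,y_s\in\mathbb Z^n$ such that the polynomials*
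$$f_{i,\mathbf j}=\partial_{y_1}^{[j_1]}\cdots\partial_{y_s}^{[j_s]}f_i\qquad(1\le i\le r,\ \ j_1+\dots+j_s<d_i)$$
*are algebraically independent.*

*Proof.* The number of these polynomials is $m=\sum_i\binom{d_i-1+s}{s}\le B$. Write
$$\nabla F_i(x+t_1y_1+\dots+t_sy_s)=\sum_{\mathbf j}v_{i,\mathbf j}(x,y_1,\dots,y_s)\,t^{\mathbf j}.$$
The vector $v_{i,\mathbf j}$ is homogeneous of degree $j_l$ in $y_l$ and of degree $d_i-1-\sum j_l$ in $x$. It differs from $\nabla_xf_{i,\mathbf j}$ by terms of lower degree in $x$.

It suffices to show that the $m$ vectors $v_{i,\mathbf j}$ are linearly independent at some point of $\mathbb C^{n(s+1)}$. In that case some $m\times m$ minor is a nonzero polynomial, and it remains nonzero in $x$ for suitable integer vectors $y_l$. It is then the leading form of a Jacobian minor of the $f_{i,\mathbf j}$, which gives algebraic independence.

Suppose instead that the vectors are dependent everywhere. The relations are parametrised by $\mathbb P^{m-1}$. By the fibre dimension theorem, there is a fixed $\beta\ne0$ for which
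$$\sum_{i,\mathbf j}\beta_{i,\mathbf j}v_{i,\mathbf j}=0$$
defines a set of codimension at most $m-1$.

Give $x$ weight $1$ and $y_l$ weight $d^l$. The weight of $v_{i,\mathbf j}$ determines the pair $(d_i,\mathbf j)$. Let $(d',\mathbf j)$ be the pair of highest weight that occurs with a nonzero coefficient. By (D1), the cone
$$\sum_{i:\,d_i=d'}\beta_{i,\mathbf j}v_{i,\mathbf j}=0$$
has codimension at most $m-1$.

On the diagonal $x=y_1=\dots=y_s$, the left side is a positive multinomial coefficient times $\sum_{d_i=d'}\beta_{i,\mathbf j}\nabla F_i(x)$. So the intersection with the diagonal lies in $V^*$. By (D2), $B\le m-1$, a contradiction. ∎

## 4. The major arcs

Assume from now on that $B\ge n_0(d,r)$. Birch's treatment of $\mathfrak S$ and $\mathfrak J$ uses Weyl differencing, so we need a different one. Since $d\ge3$ and $s\ge7$,
$$B\ge r\binom{d+6}{7}\ge18r(d-1).\tag{4}$$

We use three standard facts about the log canonical threshold of the ideal generated by a tuple $h$ of polynomials in $m$ variables.

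**(L1)** [M] We have $\operatorname{lct}(h)=\inf_{k\ge1}k^{-1}\operatorname{codim}Z_k$, where $Z_k$ is the set of zeros of $h$ in $(\mathbb C[t]/t^k)^m$.

**(L2)** [M] The threshold at a point does not increase on restriction to a smooth subvariety through that point.

**(L3)** Suppose that $h$ has integer coefficients and $0<c<\operatorname{lct}(h)$. Then $|h|^{-c}$ is locally integrable on $\mathbb R^m$, and $\int_{\mathbb Z_p^m}|h|_p^{-c}$ is bounded uniformly in $p$.

To see (L3), take a log resolution over $\mathbb Q$ with numerical data $(N_i,\nu_i)$, so that $\nu_i-cN_i>0$. A change of variables gives finiteness at each place. For all but finitely many $p$, Denef's formula ([De], and [VZ, §2] for ideals) expresses the $p$-adic integral as
$$p^{-m}\sum_Jc_J\prod_{i\in J}\frac{p-1}{p^{\nu_i-cN_i}-1}.$$
Here $c_J\ll p^{m-|J|}$ counts the $\mathbb F_p$-points lying on exactly the divisors indexed by $J$. The expression is therefore bounded.

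**Lemma 9.** *Let $c=3r+9$.*

*(a) Among pairs $(a,x)$ modulo $p^k$ with $a\not\equiv0\bmod p$, the proportion satisfying $\sum a_i\nabla f_i(x)\equiv0\bmod p^k$ is $O(p^{-ck})$, uniformly in $p$ and $k$.*

*(b) The set of real $(a,x)$ with $1\le|a|\le2$, $x\in\operatorname{supp}w$ and $|\sum a_i\nabla F_i(x)|\le\varepsilon$ has volume $O(\varepsilon^c)$.*

*Proof.* By scaling $a$, we may work on the $r$ affine spaces $a_i=1$. We claim that on each of them the ideal generated by $\sum a_i\nabla f_i(x)$ has threshold at least $B/(d-1)$. This exceeds $c$ by (4). So (L3) and Markov's inequality give (a). They also give (b), on applying the claim with $F$ in place of $f$.

By (L2), it suffices to prove the claim for fixed $a\in\mathbb C^r\setminus\{0\}$. Put $g=a\cdot f$ and $G=\sum_{d_i=d'}a_iF_i$, where $d'$ is the largest $d_i$ with $a_i\ne0$. Then $\{\nabla G=0\}\subset V^*$, and $G$ is the leading form of $g$.

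We bound from below the codimension of $\{x(t):\nabla g(x(t))\equiv0\bmod t^k\}$. By (D1), we may replace $g$ by $G$. By (D2), we may then restrict to $x(t)$ of degree less than $\ell=\lceil k/(d-1)\rceil$.

For such $x(t)$, the vector $\nabla G(x(t))$ has degree less than $k$, so the congruence forces it to vanish identically. Hence $x(1),\dots,x(\ell)\in V^*$. These values are coordinates on the space of such $x(t)$. The codimension is thus at least $\ell B\ge kB/(d-1)$, and (L1) proves the claim. ∎

**Lemma 10.** *For $b\ge1$ and $Y\ge1$,*
$$A(b):=\sum_{a\bmod b}^{*}|C(a/b)|\ll b^{-5/2},\qquad \int_{Y\le|\gamma|\le2Y}|I(\gamma)|\,d\gamma\ll Y^{-3}.$$

*Proof.* The function $A$ is multiplicative, so for the first bound it suffices to prove $A(p^k)\ll p^{-3k}$ uniformly.

For $k=1$ we use Katz's extension of Deligne's bound [K]. Suppose that a polynomial over $\mathbb F_p$ has degree prime to $p$ and that its leading form has an affine singular locus of dimension $\sigma$. Then its complete exponential sum is $O(p^{(n+\sigma)/2})$, with a constant depending only on $n$ and the degree. For large $p$, reduction modulo $p$ preserves $\dim V^*$. Hence $A(p)\ll p^{r-B/2}\le p^{-3}$.

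For $k\ge2$, put $\ell=\lfloor k/2\rfloor\ge k/3$. Replace $x$ by $x+p^{k-\ell}z$ and average over $z$. This bounds $|C(a/p^k)|$ by the proportion of $x$ with $\sum a_i\nabla f_i(x)\equiv0\bmod p^\ell$. By Lemma 9(a), $A(p^k)\ll p^{kr-c\ell}\le p^{-3k}$.

For the integral, write $\gamma=Ya$ and $\phi=a\cdot F$. Split $I(\gamma)$ using $\psi(Y^{1/3}\nabla\phi)$, where $\psi$ is a smooth bump function equal to $1$ near $0$. On the complementary piece we have $|\nabla\phi|\gg Y^{-1/3}$, and each integration by parts gains a factor $Y^{-1/3}$. Thus
$$|I(Ya)|\ll\operatorname{vol}\{x\in\operatorname{supp}w:|\nabla\phi(x)|\ll Y^{-1/3}\}+Y^{-r-3}.$$
Integrating and using Lemma 9(b) gives the bound $O(Y^{r-c/3})=O(Y^{-3})$. ∎

So $\mathfrak S$ and $\mathfrak J$ converge absolutely. Fourier inversion gives the following descriptions.

- We have $\mathfrak S=\prod_p\sigma_p$, where $\sigma_p=1+O(p^{-3})$ is the continuous density of the image of Haar measure under $f:\mathbb Z_p^n\to\mathbb Z_p^r$.
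- The function $\mathfrak J$ is the density of the image of $w(x)\,dx$ under $F$. It is $C^1$ and compactly supported.

In particular, $0\le M(N)\ll P^{n-D}$, and $M$ is supported on $O(P^D)$ points. By the implicit function theorem, each local density is positive at the image of any point where the Jacobian has rank $r$. In the real case we also require $w>0$ at that point.

Let $S(\alpha)=\sum_xw(x/P)e(\alpha\cdot f(x))$. Let $\mathfrak M(L)\subset(\mathbb R/\mathbb Z)^r$ consist of the points
$$\alpha_i=a_i/b+\gamma_iP^{-d_i}\quad(1\le i\le r),\qquad b\le L,\quad|\gamma|\le L.$$

**Lemma 11.** *For $2\le L\le P^{1/(2r+4)}$, uniformly in $N$,*
$$\int_{\mathfrak M(L)}|S(\alpha)|\,d\alpha\ll P^{n-D},\qquad \int_{\mathfrak M(L)}S(\alpha)e(-\alpha\cdot N)\,d\alpha=M(N)+O(P^{n-D}/L).$$

*Proof.* The boxes around distinct points $a/b$ are disjoint, and their total measure is $O(L^{2r+1}P^{-D})$. Splitting $x$ into classes modulo $b$ and comparing sums with integrals gives
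$$S(\alpha)=P^nC(a/b)I(\gamma)+O(P^{n-1}L^2).$$
The error contributes $O(P^{n-D-1}L^{2r+3})=O(P^{n-D}/L)$. Lemma 10 bounds the main terms and the tails. ∎

## 5. Proof of Theorem 1

**Step 1: the Taylor coefficients along a line are almost uniform.** Take $y_1,\dots,y_s$ from Lemma 8 and put $y=y_1$. Write
$$f_i(x+ty)=\sum_{0\le j<d_i}c_{ij}(x)t^j+F_i(y)t^{d_i},\qquad \mathbf c(x)=(c_{ij}(x))_{i,j}.$$
Let $\Phi=(c_{ij},d_i-j)_{i,j}$ and $K=\sum_{i,j}(d_i-j)$, so that $|G_\Phi|=q^K$. By the choice of $s$,
$$2^{1-s}E(\Phi)=2^{1-s}\sum_i\binom{d_i+1}{3}<\frac{2}{4r^2d^3}\cdot\frac{rd^3}{6}=\frac1{12r}.$$
Choose $\theta>2^{1-s}E(\Phi)$ and $\eta>0$ such that
$$\theta+(K+1)\eta<\frac1{12r}.\tag{5}$$
Take $q$ and $X$ as in §2, and put $L=P^{1/(12r)}$. Lemma 11 applies to both $L$ and $L^2$.

By Proposition 7 with the directions $y_2,\dots,y_s$, the system $\Phi$ is $\theta$-flat. Apply this to the density $\kappa(v)=q^K\Pr(\Phi(X)=v)$. Let $\pi$ be the probability mass function of $\mathbf c(X)$. Since $\mathbf c(X)$ determines $\Phi(X)$, there is $\delta_1>0$ such that
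$$\Pr(\mathcal E)\ll P^{-\delta_1},\qquad\text{where }\ \mathcal E=\{\pi(\mathbf c(X))>q^{\theta-K}\}.\tag{6}$$

**Step 2: removing the major arcs.** Let $u(N)=\operatorname{sgn}(R(N)-M(N))$ and $\hat u(\alpha)=\sum_Nu(N)e(-\alpha\cdot N)$. The function $u$ is supported on $O(P^D)$ points, so $\int|\hat u|^2\ll P^D$. Write $u=u_1+u_2$, where
$$u_1(N)=\int_{\mathfrak M(L)}\hat u(\alpha)e(\alpha\cdot N)\,d\alpha.$$
By Lemma 11,
$$\sum_Nu_1(N)R(N)=\sum_Nu(N)\int_{\mathfrak M(L)}S(\alpha)e(-\alpha\cdot N)\,d\alpha=\sum_Nu(N)M(N)+O(P^n/L).$$
Therefore
$$\sum_N|R(N)-M(N)|\ll P^n\big(L^{-1}+|\mathbb E\,u_2(f(X))|\big).\tag{7}$$

The function $u_2$ need not be bounded uniformly in $P$. However, for any fixed $A$,
$$\sum_{|x|\le AP}|u_2(f(x))|^2\ll P^n.\tag{8}$$
Since $|u|\le1$, it suffices to prove this for $u_1$. Take a smooth compactly supported weight $\tilde w\ge1_{[-A,A]^n}$, with exponential sum $\tilde S$. We have $\mathfrak M(L)-\mathfrak M(L)\subset\mathfrak M(L^2)$. Hence, by Lemma 11,
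$$\sum_x\tilde w(x/P)|u_1(f(x))|^2=\iint_{\mathfrak M(L)^2}\hat u(\alpha)\overline{\hat u(\beta)}\,\tilde S(\alpha-\beta)\,d\alpha\,d\beta\le\int|\hat u|^2\int_{\mathfrak M(L^2)}|\tilde S|\ll P^n.$$

**Step 3: averaging along the line.** For an integer vector $\mathbf c=(c_{ij})$, put
$$U(\mathbf c)=\frac1q\sum_{t=1}^qu_2\bigg(\Big(\sum_{j<d_i}c_{ij}t^j+F_i(y)t^{d_i}\Big)_{i\le r}\bigg).$$
Then $U(\mathbf c(x))$ is the average of $u_2(f(x+ty))$ over $1\le t\le q$. By (1), (8) and the Cauchy–Schwarz inequality,
$$\mathbb E\,u_2(f(X))=\mathbb E\,U(\mathbf c(X))+O(P^{-\eta}),\qquad \mathbb E\,|U(\mathbf c(X))|^2\ll1.$$

For a suitable constant $A$, the vector $\mathbf c(X)$ lies in the box $\mathcal B=\{|c_{ij}|\le AP^{d_i-j}\}$. Apply Cauchy–Schwarz separately on $\mathcal E$ and on its complement. With (6), this gives
$$|\mathbb E\,u_2(f(X))|\ll P^{-\eta}+P^{-\delta_1/2}+\Big(q^{\theta-K}\sum_{\mathbf c\in\mathcal B}|U(\mathbf c)|^2\Big)^{1/2}.\tag{9}$$

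**Step 4: the second moment.** We show that
$$\sum_{\mathbf c\in\mathcal B}|U(\mathbf c)|^2\ll P^{K+\eta}/L.\tag{10}$$

Extend the sum over the constant coefficients $(c_{i0})_i$ to all of $\mathbb Z^r$. By Parseval's identity, that sum equals
$$\int_{\alpha\notin\mathfrak M(L)}|\hat u(\alpha)|^2\,\bigg|\frac1q\sum_{t=1}^qe\Big(\sum_i\alpha_i\big(c_{i1}t+\dots+F_i(y)t^{d_i}\big)\Big)\bigg|^2d\alpha .$$

Next sum over the $c_{i1}$ with the majorant $\prod_i\omega(c_{i1}/P^{d_i-1})$. Here $\omega\ge1_{[-A,A]}$ is a Schwartz function whose Fourier transform is supported in $[-1,1]$. Expand the square as a sum over $t,t'$. By Poisson summation, a pair contributes only if $t-t'$ lies in
$$\mathcal H(\alpha)=\{h\in\mathbb Z:\ |h|<q,\ \ \|h\alpha_i\|\le P^{1-d_i}\text{ for all }i\}.$$
Summing the remaining coefficients trivially and using $\int|\hat u|^2\ll P^D$, we get
$$\sum_{\mathbf c\in\mathcal B}|U(\mathbf c)|^2\ll\frac{P^K}{q}\sup_{\alpha\notin\mathfrak M(L)}\#\mathcal H(\alpha).$$

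Fix a real representative of $\alpha\notin\mathfrak M(L)$. For nonzero $h\in\mathcal H(\alpha)$, let $m(h)\in\mathbb Z^r$ be the nearest integer vector to $h\alpha$. Since every $d_i\ge2$, any two such $h,h'$ satisfy
$$|h'm(h)-hm(h')|\le2q/P<1.$$
So $m(h)/h$ is a single rational vector $a/b$, which we write in lowest terms. It follows that
$$b\mid h,\qquad |h|\,|\alpha_i-a_i/b|\le P^{1-d_i}\quad\text{for all }i.$$
If $b>L$, there are at most $2q/L$ such $h$. Otherwise $|\alpha_i-a_i/b|>LP^{-d_i}$ for some $i$, and then $|h|<P/L$. In both cases $\#\mathcal H(\alpha)\ll P/L$. This proves (10).

Finally, (10) gives
$$q^{\theta-K}\sum_{\mathbf c\in\mathcal B}|U(\mathbf c)|^2\ll P^{\theta+(K+1)\eta-1/(12r)}.$$
The exponent is negative by (5). Together with (7) and (9), this proves Theorem 1. All exponents were chosen in terms of $d$, $r$ and the $d_i$ alone. ∎

## 6. Proofs of the corollaries

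### Proof of Corollary 2

The sum equals $\sum_NR(N)\prod_i\Lambda(N_i)$. By Theorem 1 we may replace $R$ by $M$. By Lemma 10 we may then truncate $\mathfrak S$ at $b\le(\log P)^{A+r}$. Both errors are acceptable.

The function $\mathfrak J$ is Lipschitz, is supported in the positive orthant, and has integral $\int w$. Apply the Siegel–Walfisz theorem in each coordinate $N_i$, for each remaining $a/b$, and then complete the sum over $b$. Up to $O(P^n\log^{-A}P)$, the result is
$$P^n\Big(\int w\Big)\sum_b\sum_{a\bmod b}^{*}C(a/b)\,\frac1{\varphi(b)^r}\sum_{v\in((\mathbb Z/b)^\times)^r}e(-a\cdot v/b).$$
The series equals $\prod_p(1-1/p)^{-r}\int_{(\mathbb Z_p^\times)^r}\sigma_p$, which is the stated product. For the Möbius function, the Siegel–Walfisz theorem has no main term. ∎

### Proof of Corollary 3

Subscripts indicate the system, and $*$ denotes convolution on $\mathbb Z^r$. For nonnegative real numbers,
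$$R_1R_2\ge\min(R_1,M_1)\min(R_2,M_2)\ge M_1M_2-M_2|R_1-M_1|-M_1|R_2-M_2|.$$
Theorem 1 and the uniform bounds for $M_f$ and $M_g$ therefore give
$$R_{f+g}=R_f*R_g\ge M_f*M_g-O(P^{n-D-\delta})\ge M_f*R_g-O(P^{n-D-\delta}).$$

We have $B(f+g)\ge B(f)+B(g)$, so Lemma 11 applies to $f+g$ as well as to $f$. With $L=P^{1/(12r)}$, it gives
$$M_f*R_g(N)=\int_{\mathfrak M(L)}S_f(\alpha)S_g(\alpha)e(-\alpha\cdot N)\,d\alpha+O(P^{n-D}/L)=M_{f+g}(N)+O(P^{n-D}/L).$$
This proves the lower bound.

Now let $H=F(x)+G(z)$, which is nonsingular. Suppose we are given nonzero zeros $\xi_\infty\in\mathbb R^n$ and $\xi_p\in\mathbb Z_p^n$ for all $p$, and a finite set $\Sigma$ of primes. Let $m$ be a high power of $\prod_{p\in\Sigma}p$. Choose $\xi\in\mathbb Z^n$ with $\xi\equiv\xi_p\bmod m\mathbb Z_p^n$ for all $p\in\Sigma$.

Apply the lower bound to the split polynomial $v\mapsto H(mv+\xi)$, with $N=0$ and a product weight that is positive at $\xi_\infty$ and supported near it. Every local density is positive, so $R(0)>0$ for large $P$. The resulting projective points $[mv+\xi]$ approximate the given points at $\infty$ and at each $p\in\Sigma$. ∎

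### Proof of Corollary 4

Choose $p_0$ so that $\prod_{p>p_0}\sigma_p\ge\frac12$ identically. For $p>p_0$, every $N$ is then represented over $\mathbb Z_p$. As $H\to\infty$, the points
$$\iota(N)=(N/H,N,\dots,N),\qquad |N|\le H,$$
equidistribute in $\Omega=[-1,1]^r\times\prod_{p\le p_0}\mathbb Z_p^r$.

**(a)** Let $\Omega_0\subset\Omega$ be the closure of the set of locally represented points. Let $\Omega_1$ be the open subset of points represented, at each place, by a point where the Jacobian has rank $r$. The compact set $\Omega_0\setminus\Omega_1$ is null. This is because $F(\mathbb Z_p^n)$ is compact, $F(\mathbb R^n)$ is semialgebraic, and the critical values lie in a proper algebraic subset.

Given $\varepsilon>0$, remove from $\Omega_0$ an open neighbourhood of this null set whose closure has measure below $\varepsilon$. A compact set $\mathcal K\subset\Omega_1$ remains. Take $w$ positive on a sufficiently large ball, and put $P=H^{1/d}$. By continuity and compactness, $M(N)\gg P^{n-D}$ whenever $\iota(N)\in\mathcal K$. By Theorem 1, only $O(H^rP^{-\delta})$ such $N$ have $R(N)=0$. Let $H\to\infty$ and then $\varepsilon\to0$.

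**(b)** The cone $V^*$ meets $F_1=F_2=0$ only at the origin. So $\dim V^*\le2$, and (a) applies. By Bertini's theorem, all but finitely many members of the pencil are smooth.

Consider the compact set of $\nu\in\Omega$ for which the member with parameter $\nu_v$ has a $\mathbb Q_v$-point, for $v=\infty$ and every prime $v\le p_0$. As in (a), remove a small neighbourhood of the null set where some $\nu_v$ is zero or gives a singular member. Call the remaining compact set $\mathcal K$.

For $\nu\in\mathcal K$, each local member is smooth and irreducible, so it has a $\mathbb Q_v$-point $x_v$ off the base locus. Then $F(x_v)=m_v\nu_v$ with $m_v\ne0$. The Jacobian has rank $2$ at $x_v$. Indeed, a nontrivial relation $\sum a_i\nabla F_i(x_v)=0$ would give $a\cdot\nu_v=0$ by Euler's identity, making the member singular. After scaling, we may assume that $x_p$ and $m_p$ are integral.

Choose a nonzero integer $m$ that has the sign of $m_\infty$ and is close to each $m_p$. By homogeneity and the implicit function theorem, $m\nu'$ is locally represented for all $\nu'$ near $\nu$. By compactness, finitely many integers $m$ suffice for all of $\mathcal K$.

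By (a), for all but $o(H^2)$ of the $N$ with $\iota(N)\in\mathcal K$, one of the corresponding equations $F(x)=mN$ has an integer solution. That solution is a rational point on $N_2F_1=N_1F_2$. Let $\varepsilon\to0$ as before. ∎
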